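\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[Knotted vortex lines in standing waves]
{Knotted vortex lines in standing waves of the nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complex-valued solutions of the stationary Schr\"odinger equation
\[
-\Delta u+u=|u|^{p-1}u\ \ \mbox{in}\ \R^3,\qquad u\in H^1(\R^3;\C),
\]
where $1<p<5$. We prove that for every knot or link $L$ there are infinitely many solutions whose zero set in some topological ball is exactly a link isotopic to $L$. This solves the nonlinear, potential-free version of Berry's problem on knotted zeros of bound states.
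\end{abstract}

\maketitle

\section{Introduction}

The standing waves $\Psi=e^{\I\tau}u(x)$ of the Schr\"odinger equation $\I\partial_\tau\Psi+\Delta\Psi+f(\Psi)=0$ which have finite energy are given by the solutions of
\begin{equation}\label{eq}
-\Delta u+u=f(u)\ \ \mbox{in}\ \R^3,\qquad u\in H^1(\R^3;\C).
\end{equation}
The model case is $f(u)=|u|^{p-1}u$ with $1<p<5$. For real solutions of \eqref{eq}, see \cite{BL,K} in the radial case and \cite{MPW,NR} in the non-radial case. Complex solutions which vanish along a straight axis go back to \cite{Li}.

The zero set of a complex function on $\R^3$ is in general a union of curves, called vortex lines. Berry \cite{Be} found bound states of the hydrogen atom whose vortex lines form a trefoil knot or a Hopf link, and asked whether more general links occur in bound states of quantum systems. Here a link is a finite disjoint union of embedded closed curves. For the two classical linear models, Enciso, Hartley and Peralta-Salas \cite{EHP1,EHP2} gave the following answer.

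\medskip
{\bf Theorem~A.} {\it Let $V(x)=|x|^2$ or $V(x)=-2/|x|$. For any link $L$, there are a diffeomorphism $\Phi$ of $\R^3$ and a complex eigenfunction of $-\Delta+V$, such that $\Phi(L)$ is a union of components of its zero set.}
\medskip

For nonlinear equations, the known results concern vortex lines which move. Enciso and Peralta-Salas \cite{EP} constructed solutions of the Gross--Pitaevskii equation, including decaying ones, in which an arbitrary link evolves and reconnects in a prescribed way during a finite time interval. In the numerical experiments of \cite{KKI}, all the vortex knots untie. On the other hand, the vortex lines of a standing wave are at rest for all time. So the nonlinear version of Berry's problem is the following: {\it which links are formed by the vortex lines of solutions of \eqref{eq}?} We know of no published example of a solution of \eqref{eq} with a knotted vortex line.

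The proof of Theorem~A takes linear combinations in eigenspaces of large dimension, and the proof in \cite{EP} uses the freedom in the initial datum. Neither is available for \eqref{eq}, which also has no small solutions and no coefficient to adjust. One may try to add up many distant copies of the ground state. However, these copies attract or repel each other, and they produce a solution only if all the forces cancel. So their positions and phases are not free either.

We shall show that nevertheless every link occurs. Our assumptions are the following.

\medskip
$(f_1)$: $f\in C^1(\C;\C)\cap C^2(\C\setminus\{0\};\C)$ in the real sense, $f(\R)\subset\R$, and $f(e^{\I\theta}z)=e^{\I\theta}f(z)$. There is $\nu\in(0,1]$, such that $|D^kf(z)|\le C|z|^{1+\nu-k}$ for $0<|z|\le1$, $k=0,1,2$.

$(f_2)$: \eqref{eq} has a positive radial classical solution $Q$ tending to zero at infinity, and the kernel of $-\Delta+1-f'(Q)$ in $H^1(\R^3;\R)$ is spanned by $\partial_1Q,\partial_2Q,\partial_3Q$.
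\medskip

Both hold in the model case, with $\nu=\min(p-1,1)$. For $(f_2)$, see \cite{K,W,CGNT}.

Our first result describes the tails of a family of solutions. For $\kappa,a\in\R$, let
\begin{equation}\label{wka}
w_{\kappa,a}(y,t)=\frac1{\sqrt{4\pi t}}\exp\Bigl(\I\kappa y_1-\kappa^2t-\frac{(y_2-a)^2}{4t}\Bigr),\qquad y\in\R^2,\ t>0.
\end{equation}
This is the solution of $\partial_tw=\Delta_yw$ whose initial datum is the density $e^{\I\kappa y_1}$ on the line $y_2=a$. Denote by $\cV$ the space of finite linear combinations of the $w_{\kappa,a}$ with real coefficients.

\begin{theorem}\label{th1}
Assume $(f_1)$ and $(f_2)$. For any $w\in\cV$, there are solutions $u_n$ of \eqref{eq} with $\|u_n\|_{L^2}\to\infty$, and positive numbers $c_n,b_n,\lambda_n$, such that
\[
c_ne^{2\lambda_n^2t}\,u_n\bigl(\lambda_ny_1,\ b_n+\lambda_ny_2,\ 2\lambda_n^2t\bigr)\to w(y,t)\quad\mbox{in}\ C^1_{loc}\bigl(\R^2\times(0,\infty)\bigr).
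\]
\end{theorem}

From Theorem~\ref{th1} we deduce our main result.

\begin{theorem}\label{th2}
Assume $(f_1)$ and $(f_2)$, and let $L$ be any link in $\R^3$. Then \eqref{eq} has solutions $u$ of arbitrarily large $L^2$ norm with the following property. There is a set $B$, which is the image of a closed ball under a diffeomorphism of $\R^3$, such that $u\ne0$ on $\partial B$, the set $\{u=0\}\cap B$ is a link isotopic to $L$, and $Du$ has rank two along this link.
\end{theorem}

By the rank condition, the link persists under $C^1$ small perturbations of $u$. The sphere $\partial B$ separates it from all the other zeros of $u$, a property which is not part of Theorem~A. We make no claim about the zeros outside $B$, or about the stability of the standing wave in time. We also point out that $B$ lies in a region where $|u|$ is exponentially small.

The solutions are sums of many copies of $Q$, arranged like a spider's web in the plane $x_3=0$. The frame of the web consists of two octagons joined by eight spokes. It is a configuration of the type found by Musso, Pacard and Wei \cite{MPW}; see \cite{AMPW} for more general networks, and \cite{WY} for the use of the number of bumps as a parameter. Between adjacent spokes we stretch straight chords of bumps, along which the phase rotates. Their spacing is larger than that of the frame, so their tension is exponentially smaller. The frame is non-degenerate in a symmetry class, and therefore it can carry such chords wherever we put them. The technique of attaching a weakly interacting family of bumps to a non-degenerate symmetric one was used by Guo, Musso, Peng and Yan \cite{GMPY} for the prescribed scalar curvature equation. Here it is applied to the reduced finite dimensional system. High above the plane, each chord produces one of the functions \eqref{wka}. Finally, we pass from Theorem~\ref{th1} to Theorem~\ref{th2} by the scheme of \cite{EHP1}, which combines a local solution, a Runge theorem and transversality. Runge theorems for the heat equation are proved in \cite{J,EGP}. We need a variant, which we prove by the usual duality argument.

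Section~2 contains the construction of the solutions and the proof of Theorem~\ref{th1}. Theorem~\ref{th2} is proved in Section~3. Some estimates for the Green's function of $-\Delta+1$ are collected in the appendix.

\section{The multi-bump solutions and their tails}

We write $\langle u,v\rangle=\mathrm{Re}\int_{\R^3}u\bar v$. Let $C_0$ be the space of continuous complex functions on $\R^3$ tending to zero at infinity, with the sup norm $\|\cdot\|$. Put
\[
g(r)=\frac{e^{-r}}r,\qquad G(x)=\frac{g(|x|)}{4\pi}.
\]
Then $G$ is the Green's function of $-\Delta+1$, and $\int G=1$. By Lemma~\ref{lA2}, $Q\le Ce^{-|x|}$, $|\nabla Q|\le CQ$, and $Q(x)/g(|x|)\to A>0$ as $|x|\to\infty$.

The real differential $Df(z)$ is symmetric, since $f$ is the gradient of a function of $|z|$. For $a\neq0$ and $b$ in a bounded subset of $\C$, we have
\begin{equation}\label{taylor}
|Df(a+b)-Df(a)|\le C|b|^\nu,\qquad |f(a+b)-f(a)-Df(a)b|\le C|a|^{\nu-1}|b|^2 .
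\end{equation}
This follows from the bound for $D^2f$ if $|b|\le|a|/2$, and from the bounds for $f$ and $Df$ otherwise.

For $z=(P,\theta)\in\R^3\times\R$, let $Q_z(x)=e^{\I\theta}Q(x-P)$. Let $\ell$ be large. A family $z_j=(P_j,\theta_j)$, $j\in J$, is called {\it admissible} if
\[
\#J\le\ell^3,\qquad |P_i-P_j|\ge\ell-1\quad\mbox{for}\ i\ne j.
\]
For such a family, we set
\[
Q_j=Q_{z_j},\qquad U=\sum_jQ_j,\qquad Z_{j,s}=\frac{\partial Q_z}{\partial z_s}\Big|_{z=z_j}\ (s=1,\cdots,4),\qquad \chi_j=\chi(\cdot-P_j),
\]
where $\chi\in C_c^\infty(B_1(0))$ is radial, non-negative and not identically zero.

We write $a\lesssim b$, or $a=O^*(b)$, if $|a|\le C\ell^Cb$ with $C$ independent of $\ell$. Define
\[
r=r(x)=\min_j|x-P_j|,\qquad \rho=\max(r,\ell-r),\qquad \Omega_j=\{x:\ |x-P_j|=r(x)\}.
\]
Then $\rho\ge\ell/2$ and $r+\rho\ge\ell$. Hence
\begin{equation}\label{vor}
\sum_{i\ne j}|Q_i|\lesssim e^{-\rho}\ \ \mbox{in}\ \Omega_j,\qquad \nu r+\rho\ge\frac{1+\nu}2\ell,\qquad r+(1+\nu)\rho\ge\Bigl(1+\frac\nu2\Bigr)\ell .
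\end{equation}

We first carry out a Lyapunov--Schmidt reduction, uniformly for all admissible families. Consider
\begin{equation}\label{lin}
\begin{cases}
-\Delta\omega+\omega-Df(U)\omega=h+\sum\limits_{j,s}c_{j,s}\chi_jZ_{j,s},\\
\langle\omega,\chi_jZ_{j,s}\rangle=0,\quad j\in J,\ s=1,\cdots,4.
\end{cases}
\end{equation}

\begin{lemma}\label{l1}
If $\ell$ is large, then for any admissible family and any $h\in C_0$, problem \eqref{lin} has a unique solution $\omega\in C_0$, $c_{j,s}\in\R$. Moreover, $\|\omega\|+\max|c_{j,s}|\le C\|h\|$, where $C$ does not depend on $\ell$ or on the family.
\end{lemma}

\begin{proof}
The map $\omega\mapsto G*(Df(U)\omega)$ is compact in $C_0$. By the Fredholm alternative, it is enough to prove the estimate. If it fails, there is a sequence of solutions with $\ell\to\infty$, $\|h\|\to0$ and $\|\omega\|+\max|c_{j,s}|=1$.

Take any sequence of indices $j$. Along a subsequence, $c_{j,s}\to c_s$, and $e^{-\I\theta_j}\omega(\cdot+P_j)$ converges locally uniformly to a bounded function $\xi$ with
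\[
-\Delta\xi+\xi-Df(Q)\xi=\sum_sc_s\chi Z_s,\qquad\langle\xi,\chi Z_s\rangle=0.
\]
Here $Z_s=-\partial_sQ$ for $s\le3$, and $Z_4=\I Q$. The matrix $\langle\chi Z_s,Z_{s'}\rangle$ is diagonal and positive. Testing with $Z_s$, we get $c_s=0$. By comparison, $\xi$ then decays exponentially. Its real part is a combination of the $\partial_sQ$ by $(f_2)$. Its imaginary part is in the kernel of $-\Delta+1-f(Q)/Q$, which is spanned by the positive function $Q$. The orthogonality conditions give $\xi=0$.

Since the indices were arbitrary, $\max|c_{j,s}|\to0$, and $\omega\to0$ uniformly in $\{r\le R\}$ for any fixed $R$. By \eqref{vor}, we can fix $R$ so that $|Df(U)|\le\frac12$ in $\{r\ge R\}$ for large $\ell$. Convolving \eqref{lin} with $G$, we obtain $\|\omega\|\le\frac12\|\omega\|+o(1)$, which is impossible.
\end{proof}

The interaction of two bumps is described by the even function
\[
W(P,\theta)=g(|P|)\cos\theta .
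\]

\begin{proposition}\label{p1}
Let $\ell$ be large. For any admissible family, there is a unique $\omega\in C_0$ with $\|\omega\|\le e^{-\ell/2}$, satisfying the orthogonality conditions in \eqref{lin}, such that $u=U+\omega$ solves
\begin{equation}\label{proj}
-\Delta u+u-f(u)=\sum_{j,s}c_{j,s}\chi_jZ_{j,s}
\end{equation}
for some real $c_{j,s}$. It depends continuously on the $z_j$. Define $F_j\in\R^4$ by
\[
F_{j,s}=-\langle-\Delta u+u-f(u),Z_{j,s}\rangle .
\]
If all the $F_j$ vanish, then all the $c_{j,s}$ vanish. Moreover,
\begin{equation}\label{force}
F_j=4\pi A^2\sum_{i\ne j}\nabla W(z_j-z_i)+O^*\bigl(e^{-(1+\frac\nu2)\ell}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We have to solve \eqref{lin} with $h=E+R(\omega)$, where
\[
E=f(U)-\sum_jf(Q_j),\qquad R(\omega)=f(U+\omega)-f(U)-Df(U)\omega .
\]
By \eqref{vor}, $|E|\lesssim e^{-\nu r-\rho}+e^{-(1+\nu)\rho}\lesssim e^{-(1+\nu)\ell/2}$. By \eqref{taylor}, $R$ has Lipschitz constant at most $Ce^{-\nu\ell/2}$ in the ball $\|\omega\|\le e^{-\ell/2}$. So Lemma~\ref{l1} and the contraction mapping theorem give existence, uniqueness and continuity, together with
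\begin{equation}\label{small}
\|\omega\|+\Bigl\|f(u)-\sum_jf(Q_j)\Bigr\|\lesssim e^{-(1+\nu)\ell/2}.
\end{equation}
For $i\ne j$ we have $\langle\chi_iZ_{i,s'},Z_{j,s}\rangle=O(e^{-\ell})$. Thus the matrix which maps $(c_{j,s})$ to $(F_{j,s})$ is diagonally dominant, and hence invertible.

It remains to prove \eqref{force}. Since $(-\Delta+1)Z_{j,s}=Df(Q_j)Z_{j,s}$, we have
\[
F_{j,s}=\sum_{i\ne j}\langle f(Q_i),Z_{j,s}\rangle+\langle D_j,Z_{j,s}\rangle,\qquad
D_j=f(u)-\sum_if(Q_i)-Df(Q_j)(u-Q_j).
\]
In $\Omega_j$, it follows from \eqref{taylor}, \eqref{vor} and \eqref{small} that
\[
\begin{split}
|D_j||Q_j|&\le C|Q_j|^\nu|u-Q_j|^2+C|Q_j|\sum_{i\ne j}|Q_i|^{1+\nu}\\
&\lesssim e^{-\nu r-2\rho}+e^{-(1+\nu)\ell}+e^{-r-(1+\nu)\rho}\lesssim e^{-(1+\frac\nu2)\ell}.
\end{split}
\]
Outside $\Omega_j$, we have $|Q_j|\lesssim e^{-\rho}$ and $|u-Q_j|\lesssim e^{-r}+e^{-(1+\nu)\ell/2}$. So \eqref{small} gives
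\[
|D_j||Q_j|\lesssim e^{-\rho-(1+\nu)\ell/2}+e^{-r-(1+\nu)\rho}\lesssim e^{-(1+\frac\nu2)\ell}.
\]
We use these bounds in $B_{2\ell}(P_j)$, and the boundedness of $D_j$ elsewhere. As $|Z_{j,s}|\le C|Q_j|$, we get $\langle D_j,Z_{j,s}\rangle=O^*(e^{-(1+\nu/2)\ell})$.

Finally, $\langle f(Q_i),Z_{j,s}\rangle$ is the derivative of
\[
\langle f(Q_i),Q_j\rangle=\cos(\theta_j-\theta_i)\,(f(Q)*Q)(P_j-P_i)
\]
with respect to the $s$-th component of $z_j$. Now \eqref{force} follows from Lemma~\ref{lA2}.
\end{proof}

Since we shall look at $u$ far away from all the bumps, we need a weighted estimate for $\omega$.

\begin{lemma}\label{l2}
Suppose that all the $F_j$ vanish. Then $u$ is a $C^2$ solution of \eqref{eq}, and
\[
|\omega|+|\nabla\omega|\lesssim e^{-\delta\ell}e^{-r(x)},
\]
where $\delta>0$ depends only on $\nu$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p1} and elliptic regularity, $u$ is a classical solution tending to zero at infinity. Define $\ep>0$ by $(1+\nu)(1-\ep)=1+\frac\nu2$. Fix $R$ so that $|f(u)|\le\ep|u|$ in $\{r\ge R\}$ for all large $\ell$. In this set, Kato's inequality gives $-\Delta|u|+(1-\ep)|u|\le0$, while $\sum_je^{-(1-\ep)|x-P_j|}$ is a supersolution. Hence $|u|\lesssim e^{-(1-\ep)r}$.

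Let $h=f(u)-\sum_jf(Q_j)$. We have just shown that $|h|\lesssim e^{-(1+\nu/2)r}$. Interpolating with \eqref{small}, we find $\delta>0$ such that
\[
|h|\lesssim e^{-\delta\ell}e^{-(1+\frac\nu4)r}\le e^{-\delta\ell}\sum_je^{-(1+\frac\nu4)|x-P_j|}.
\]
Since $\omega=G*h$, the estimate follows from Lemma~\ref{lA1}. In particular, $u\in H^1$.
\end{proof}

We now choose the family. Let $\alpha=\pi/8$ and $c_0=-\log(2\sin\alpha)\in(0,\frac12)$.

\begin{lemma}\label{l3}
For every large integer $m$, there are $\ell\in[\sqrt m,2\sqrt m]$, $d>0$ and an integer $n_*$, such that
\begin{equation}\label{bal}
g'(\ell)=2\sin\alpha\;g'(d),\qquad m\ell\sin\alpha=(n_*-1)d .
\end{equation}
Moreover, $\ell-d\to c_0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
We have $g'<0$ and
\begin{equation}\label{gg}
-\frac{g''(r)}{g'(r)}=\frac{r^2+2r+2}{r^2+r}=1+\frac1r+O\Bigl(\frac1{r^2}\Bigr).
\end{equation}
So the first equation defines a continuous function $d=d(\ell)$, and $\ell-d(\ell)\to c_0$. The function
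\[
\frac{m\ell\sin\alpha}{d(\ell)}=m\sin\alpha\Bigl(1+\frac{c_0+o(1)}\ell\Bigr)
\]
changes by an amount of order $\sqrt m$ on $[\sqrt m,2\sqrt m]$. Hence it takes an integer value.
\end{proof}

Put
\[
\mathbf e=(\sin\alpha,\cos\alpha,0),\qquad \mathbf e'=(-\sin\alpha,\cos\alpha,0),\qquad \mathbf e_1=(1,0,0),\qquad r_i=\frac d{\sin\alpha}+i\ell .
\]
The {\it spoke} consists of the points $(r_i\mathbf e,0)$, $i=0,\cdots,m$. Given integers $i\in[0,m]$, $n\ge1$ and $N$, the {\it chord} of type $(i,n,N)$ consists of the points
\begin{equation}\label{chord}
\bigl((j\bar d,\ r_i\cos\alpha,\ 0),\ (j-n)\varphi\bigr),\quad |j|\le n,\qquad\mbox{where}\ \ \bar d=\frac{r_i\sin\alpha}n,\ \ \varphi=\frac{\pi N}n .
\end{equation}
We call $\bar d$ its spacing and $\varphi$ its twist. Phases are taken modulo $2\pi$, so the ends of the chord are $(r_i\mathbf e,0)$ and $(r_i\mathbf e',0)$.

The {\it frame} consists of the spoke, the inner chord of type $(0,1,0)$, the outer chord of type $(m,n_*,n_*)$, and their images under the rotations by multiples of $2\alpha$ about the $x_3$-axis. By \eqref{bal}, both chords have spacing $d$. Their twists are $0$ and $\pi$.

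Next, we fix a function
\begin{equation}\label{w}
w=\sum_{k=1}^M\sigma_kw_{\kappa_k,a_k},\qquad\sigma_k=\pm1,\qquad a_1,\cdots,a_M\ \mbox{distinct}.
\end{equation}
From now on, the constants may depend on $w$. Let $\eta=\nu/20$, and define
\[
i_k=\Bigl\lfloor\frac m2+\frac{ma_k}{\ell\cos\alpha}\Bigr\rfloor,\qquad n_k=\Bigl\lfloor\frac{r_{i_k}\sin\alpha}{(1+\eta)\ell}\Bigr\rfloor .
\]
Choose an integer $N_k$ with
\[
(-1)^{N_k}=\sigma_k,\qquad\Bigl|N_k-\frac{\kappa_kr_{i_k}\sin\alpha}{\pi m}\Bigr|\le1 .
\]
The {\it light chords} are the chords of type $(i_k,n_k,N_k)$, $k=1,\cdots,M$, and their rotated images. Note that $m$ and $n_k$ are of order $\ell^2$, that $i_k=\frac m2+O(\ell)$, and that $|i_k-i_{k'}|\to\infty$ for $k\ne k'$. The spacing $d_k$ and the twist $\varphi_k$ satisfy
\begin{equation}\label{light}
d_k=(1+\eta)\ell+O(\ell^{-1}),\qquad\frac{m\varphi_k}{d_k}=\kappa_k+O(\ell^{-1}).
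\end{equation}
In particular, $\varphi_k\to0$.

Let $z_j^0$, $j\in J$, be the points of the frame and of the light chords, each counted once. Then $\#J\le C\ell^2$. We write $i\sim j$ if $z_i^0$ and $z_j^0$ are consecutive on a spoke or on a chord. In this case $|P_i^0-P_j^0|\ge d\ge\ell-\frac12$. Two of the segments which carry the spokes and the chords either are at distance at least $2d$, or meet at one of the $P_j^0$ at an angle at least $3\pi/8$. Since $2\sin\frac{3\pi}{16}>1.11$, we have
\begin{equation}\label{far}
|P_i^0-P_j^0|\ge1.11\,d\qquad\mbox{if}\ i\ne j,\ i\not\sim j .
\end{equation}

Let $\cG$ be the group generated by the above rotations and by the reflections $x_1\mapsto-x_1$ and $x_3\mapsto-x_3$. For $\gamma\in\cG$, let $s(\gamma)=\pm1$ be the determinant of its restriction to the plane $x_3=0$. We let $\gamma$ act on $\R^3\times\R$ by $\gamma(P,\theta)=(\gamma P,s(\gamma)\theta)$. It acts on functions by $\gamma u=u\circ\gamma^{-1}$ if $s(\gamma)=1$, and by $\gamma u=\bar u\circ\gamma^{-1}$ if $s(\gamma)=-1$. This action preserves \eqref{eq} and $\langle\cdot,\cdot\rangle$, and $\gamma Q_z=Q_{\gamma z}$. Since $2n\varphi\in2\pi\mathbb Z$ in \eqref{chord}, the group $\cG$ permutes the $z_j^0$, and thus acts on $J$. Define
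\[
\cX=\bigl\{\xi\in(\R^4)^J:\ \xi_{\gamma j}=\gamma\xi_j\ \ \mbox{for all}\ \gamma\in\cG,\ j\in J\bigr\},\qquad|\xi|=\max_j|\xi_j| .
\]
We look for a zero of $(F_j)$ of the form $z_j=z_j^0+\xi_j$, with $\xi\in\cX$ and $|\xi|\le\frac14$. Such a family is admissible, and its centers lie in the plane $x_3=0$. By the uniqueness in Proposition~\ref{p1}, $u$ is $\cG$-invariant. The vector $F_j$ is the gradient at $z_j$ of the $\cG$-invariant function $z\mapsto-\langle-\Delta u+u-f(u),Q_z\rangle$. Therefore $(F_j)\in\cX$.

Let $\mu_j=g(\ell)$ if $z_j^0$ belongs to the frame, and $\mu_j=g(d_k)$ if $z_j^0$ is an interior point of a light chord of spacing $d_k$. We define two maps with values in $\cX$ by
\[
\mathcal F_j(\xi)=\frac{F_j}{4\pi A^2\mu_j},\qquad\cM_j(\xi)=\frac1{\mu_j}\sideset{}{'}\sum_{i\sim j}\nabla W(z_j-z_i).
\]
The prime means that, if $z_j^0$ belongs to the frame, then only its neighbors in the frame are counted. The omitted terms are $O^*(e^{-(1+\eta)\ell})$. Since $2\eta\le\min(\frac\nu2,\frac1{10})$, it follows from \eqref{force}, \eqref{light} and \eqref{far} that
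\begin{equation}\label{FM}
|\mathcal F(\xi)-\cM(\xi)|\lesssim e^{-\eta\ell}.
\end{equation}

The next result is the non-degeneracy of the web.

\begin{proposition}\label{p2}
We have $\cM(0)=0$. For large $m$, the map $D\cM(0):\cX\to\cX$ is invertible, and $\|D\cM(0)^{-1}\|\lesssim1$.
\end{proposition}

\begin{proof}
At an interior point of a spoke or of a chord, the two terms in $\cM_j(0)$ cancel, because $\nabla W$ is odd. At $r_0\mathbf e$ and $r_m\mathbf e$, the $\theta$-component is zero, and the sum of the spatial components is $\pm\bigl(2\sin\alpha\,g'(d)-g'(\ell)\bigr)\mathbf e$. This is zero by \eqref{bal}.

Now let $\xi\in\cX$ satisfy $|D\cM(0)\xi|\le1$. We need to show that $|\xi|\lesssim1$. The group $\cG$ contains the reflection in the vertical plane through $\mathbf e$. So the value of $\xi$ at $r_i\mathbf e$ is $(t_i\mathbf e,0)$ for some $t_i\in\R$.

\textbf{Step~1.} Consider any one of our chords between $\mathbf e'$ and $\mathbf e$, with its points numbered as in \eqref{chord}. At its interior points, we have
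\[
|H(\xi_{j+1}-2\xi_j+\xi_{j-1})|\le Cg(\bar d),\qquad H=D^2W(\bar d\mathbf e_1,\varphi).
\]
In the variables $P_2$ and $P_3$, the matrix $H$ is multiplication by $g'(\bar d)\cos\varphi/\bar d$. In the variables $(P_1,\theta)$, it is
\[
\begin{pmatrix}g''(\bar d)\cos\varphi&-g'(\bar d)\sin\varphi\\-g'(\bar d)\sin\varphi&-g(\bar d)\cos\varphi\end{pmatrix},
\]
whose determinant is $-gg''\cos^2\varphi-(g')^2\sin^2\varphi\le-g^2$. As $|\cos\varphi|\ge\frac12$, we get $|H^{-1}|\le C\ell/g(\bar d)$. So the second differences of $\xi$ along the chord are $O^*(1)$. Since $n\le C\ell^2$, summation gives
\begin{equation}\label{inc}
\xi_j-\xi_{j-1}=\frac{\xi_n-\xi_{-n}}{2n}+O^*(1)=\Bigl(\frac{t_i\sin\alpha}n\,\mathbf e_1,\ 0\Bigr)+O^*(1).
\end{equation}
Thus it is enough to prove that $t_i=O^*(1)$ for all $i$.

\textbf{Step~2.} At the interior points of the spoke, we have $t_{i+1}-2t_i+t_{i-1}=O(1)$. Hence
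\[
t_{i+1}-t_i=\tau+O^*(1),\qquad\mbox{where}\ \ \tau=\frac{t_m-t_0}m .
\]
We take the $\mathbf e$-components of the equations at $r_0\mathbf e$ and $r_m\mathbf e$. Using \eqref{inc} for the inner and the outer chord, we obtain
\[
\begin{split}
-g''(\ell)\tau+2\sin\alpha\;g''(d)\,t_0\sin\alpha&=O^*(g(\ell)),\\
g''(\ell)\tau-2\sin\alpha\;g''(d)\,\frac{t_m\sin\alpha}{n_*}&=O^*(g(\ell)).
\end{split}
\]
With $\beta=g''(\ell)/(2\sin\alpha\,g''(d))$, these read
\[
t_0\sin\alpha=\beta\tau+O^*(1),\qquad t_m\sin\alpha=n_*\beta\tau+O^*(1).
\]
Subtracting, and using the second equation in \eqref{bal}, we find
\[
(n_*-1)\Bigl(\frac d\ell-\beta\Bigr)\tau=O^*(1).
\]
By the first equation in \eqref{bal} and by \eqref{gg},
\[
\beta=\frac{g''(\ell)/g'(\ell)}{g''(d)/g'(d)}=1+O(\ell^{-2}),\qquad\mbox{while}\qquad\frac d\ell=1-\frac{c_0+o(1)}\ell .
\]
Since $c_0\ne0$, we conclude that $\tau=O^*(1)$. So $t_0=O^*(1)$, and then $t_i=O^*(1)$ for all $i$.
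\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Any element of $\cV$ is a $C^1_{loc}$ limit of positive multiples of functions of the form \eqref{w}. To see this, approximate the coefficients by rational numbers, clear the denominators, and move the repeated values of $a$ slightly apart. By a diagonal argument, we may therefore assume that $w$ is given by \eqref{w}.

\textbf{Step~1.} We solve $\mathcal F(\xi)=0$. From the definition of $\mu_j$, we have $|\cM(\xi)-D\cM(0)\xi|\le C|\xi|^2$. By \eqref{FM} and Proposition~\ref{p2},
\[
|\xi-D\cM(0)^{-1}\mathcal F(\xi)|\lesssim e^{-\eta\ell}+|\xi|^2 .
\]
So for large $m$, the continuous map $\xi\mapsto\xi-D\cM(0)^{-1}\mathcal F(\xi)$ sends the ball $|\xi|\le e^{-\eta\ell/2}$ of $\cX$ into itself. Brouwer's theorem gives a zero of $\mathcal F$ in this ball. By Lemma~\ref{l2}, we obtain a solution $u_m=U+\omega$ of \eqref{eq}. Clearly $\|u_m\|_{L^2}^2\ge c\,\#J\to\infty$.

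\textbf{Step~2.} Let $(y,t)$ stay in a compact subset of $\R^2\times(0,\infty)$. Put $b=\frac12m\ell\cos\alpha$, and write
\[
x=(my_1,\ b+my_2,\ 2m^2t),\qquad P_j=(mY_{j,1},\ b+mY_{j,2},\ 0).
\]
Then $|Y_j|\le C\ell$. A direct computation gives
\[
e^{x_3}g(|x-P_j|)=\frac{2\pi}{m^2}\,\Gamma_m(y-Y_j,t),
\]
where
\[
\Gamma_m(Y,t)=\frac1{4\pi s}\exp\Bigl(-\frac{|Y|^2}{2(s+t)}\Bigr),\qquad s=\Bigl(t^2+\frac{|Y|^2}{4m^2}\Bigr)^{\frac12}.
\]
For $|Y|\le C\ell$ we have $|Y|/m\to0$, and hence $|\Gamma_m|+|\nabla_{Y,t}\Gamma_m|\le Ce^{-c|Y|^2}$. Moreover, $\Gamma_m$ converges in $C^1_{loc}$ to the heat kernel $\Gamma(Y,t)=(4\pi t)^{-1}e^{-|Y|^2/4t}$.

Define
\[
v_m(y,t)=\frac{(1+\eta)\ell m}{2\pi A}\,e^{x_3}u_m(x).
\]
Note that $|x-P_j|\ge x_3\ge cm^2$ for all $j$, and that a derivative in $(y,t)$ costs only a power of $\ell$. By Lemmas~\ref{l2} and \ref{lA2}, we may thus drop $\omega$ and replace $Q$ by $Ag$, with an error which tends to zero in $C^1$. This gives
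\begin{equation}\label{sum}
v_m(y,t)=\frac{(1+\eta)\ell}m\sum_{j\in J}e^{\I\theta_j}\,\Gamma_m(y-Y_j,t)+o(1)\qquad\mbox{in}\ C^1 .
\end{equation}
Since $|\xi|\le e^{-\eta\ell/2}$, we may also replace $z_j$ by $z_j^0$ in \eqref{sum}.

If $z_j^0$ is not on one of the $M$ light chords between $\mathbf e'$ and $\mathbf e$, then $P_j^0$ is at distance at least $cm\ell$ from $(0,b,0)$. So $|Y_j|\ge c\ell$, and the sum of all such terms is $O^*(e^{-c\ell^2})$. On the $k$-th light chord, numbered as in \eqref{chord}, we have
\[
Y_j=\bigl(s_j,\ a_k+O(\ell^{-1})\bigr),\qquad s_j=\frac{jd_k}m,\qquad e^{\I\theta_j}=\sigma_k\exp\Bigl(\I\,\frac{m\varphi_k}{d_k}\,s_j\Bigr),\qquad|j|\le n_k .
\]
The mesh $d_k/m$ tends to zero, and $n_kd_k/m\to\infty$. By \eqref{light} and the Gaussian bound for $\Gamma_m$, the corresponding part of \eqref{sum} is a Riemann sum which converges in $C^1$ to
\[
\sigma_k\int_\R e^{\I\kappa_ks}\,\Gamma\bigl(y-(s,a_k),t\bigr)\,ds=\sigma_kw_{\kappa_k,a_k}(y,t).
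\]
Hence $v_m\to w$, and the theorem follows with $\lambda=m$.
\end{proof}

\section{Proof of the main result}

In this section we work in $\R^3$ with the coordinates $(y_1,y_2,t)$. Set
\[
\cH=\partial_t-\Delta_y,\qquad\Pi=\{y_1>0,\ t>0\}.
\]
We extend $\Gamma$ by zero for $t\le0$. It is then a locally integrable fundamental solution of $\cH$. For a compact set $K$, let $\widehat K$ be the union of $K$ and of the bounded components of $\{t=t_0\}\setminus K$, for all $t_0\in\R$.

\begin{lemma}\label{l4}
Let $K\subset\Pi$ be compact. Suppose that $\psi\in C^\infty(\R^3;\C)$ and that $\cH\psi=0$ almost everywhere in $\widehat K$. Then $\psi$ is a uniform limit on $K$ of elements of $\cV$.
\end{lemma}

\begin{proof}
Let $\mu$ be a complex measure on $K$ with $\mathrm{Re}\int w\,d\mu=0$ for all $w\in\cV$. By the Hahn--Banach theorem, it is enough to show that $\int\psi\,d\mu=0$.

Let $S$ be the reflection $y_1\mapsto-y_1$, and let $\tilde\mu=\mu+S_*\bar\mu$. Since $w_{\kappa,a}\circ S=\overline{w_{\kappa,a}}$, we have $\int w_{\kappa,a}\,d\tilde\mu=0$ for all $\kappa$ and $a$. We take $\kappa=\zeta_1$, multiply by $e^{\I\zeta_2a}$ and integrate in $a$. This shows that the entire function
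\[
\Lambda(\zeta,\tau)=\int e^{\I\zeta\cdot y-\tau t}\,d\tilde\mu(y,t)
\]
satisfies $\Lambda(\zeta,\zeta_1^2+\zeta_2^2)=0$ for $\zeta\in\R^2$, and hence for $\zeta\in\C^2$. So $\Lambda/(\tau-\zeta_1^2-\zeta_2^2)$ is entire.

Recall that if the Fourier--Laplace transform of a compactly supported distribution $\phi$, divided by a polynomial $P$, is entire, then $P(D)v=\phi$ has a compactly supported solution \cite[Theorem~7.3.2]{H}. Thus there is a compactly supported distribution $v$ with
\[
(-\partial_t-\Delta_y)v=\tilde\mu .
\]
Since $v$ has compact support, it equals the convolution of $\tilde\mu$ with $\Gamma(y,-t)$. So $v\in L^1(\R^3)$.

Outside $K\cup SK$, the function $v$ is smooth, and analytic in $y$. A point of $\Pi\setminus\widehat K$ can be joined to infinity, in its plane $t=t_0$, by a path which avoids $K$. If this path reaches the line $y_1=0$, we continue along this line instead, so that it also avoids $SK$. By analyticity, $v=0$ in $\Pi\setminus\widehat K$. Take $\vartheta\in C_c^\infty(\Pi)$ equal to $1$ near the convex hull of $K$, which contains $\widehat K$. Then
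\[
\int\psi\,d\mu=\int\vartheta\psi\,d\tilde\mu=\int v\,\cH(\vartheta\psi)=\int_{\widehat K}v\,\cH\psi=0 .
\]
\end{proof}

Lemma~\ref{l4} imposes no condition on a set of measure zero. We use this to keep the approximating function away from zero on a two dimensional complex which contains the link.

\begin{proposition}\label{p3}
For any link $L$, there are $w\in\cV$ and a set $B\subset\Pi$, which is the image of a closed ball under a diffeomorphism of $\R^3$, such that $w\ne0$ on $\partial B$, the set $\{w=0\}\cap B$ is a link isotopic to $L$, and $Dw$ has rank two along this link.
\end{proposition}

\begin{proof}
\textbf{Step~1.} We put $L$ in a convenient position. Draw a diagram of $L$ in a closed disc $D\subset\Pi\cap\{y_2=0\}$. We arrange that the crossings have distinct values of $t$, and that near each crossing the upper strand is parallel to the $t$-axis. Then we lift the upper strands. So we may assume that $L$ is smooth and lies in $D$, except for finitely many bridges
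\[
\{(q_i,h_i(t),t):\ t\in I_i\}.
\]
Here the $I_i$ are disjoint compact intervals, the $q_i$ are constants, and $h_i\ge0$ vanishes near the ends of $I_i$. Define
\[
\Sigma=D\cup\bigcup_i\{(q_i,y_2,t):\ t\in I_i,\ 0\le y_2\le h_i(t)\}.
\]
This is a compact set of measure zero which contains $L$. Let $\varrho$ be the distance to $L$, and put $T_\ep=\{\varrho\le\ep\}$ and $K_\ep=\Sigma\cup T_\ep$. We claim that for small $\ep$,
\begin{equation}\label{hull}
\widehat{K_\ep}\subset\Sigma\cup T_{4\ep}.
\end{equation}

Let $(y,t)\notin\Sigma\cup T_{4\ep}$. We must join this point to infinity in its plane, avoiding $K_\ep$. If $y_2\le0$, we let $y_2$ decrease to $-\infty$. This ray misses $\Sigma$, and $\varrho$ does not decrease along it.

Suppose that $y_2>0$. At most one interval $I_i$ is within distance $\ep$ of $t$. We move $y$ along a segment by $(\pm2\ep,2\ep)$, with the sign chosen so that $|y_1-q_i|$ increases; if there is no such interval, either sign will do. This segment misses $\Sigma$. It misses $T_\ep$, because its length is less than $3\ep$. We then let $y_1\to\pm\infty$, with the same sign. On this ray $y_2>2\ep$ and $|y_1-q_i|\ge2\ep$, so it misses $K_\ep$. This proves \eqref{hull}.

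\textbf{Step~2.} There is a smooth function $\psi_0:\R^3\to\C$ whose zero set is $L$, and whose differential has rank two on $L$. Indeed, by Alexander duality there is a smooth map $\R^3\setminus L\to S^1$ of degree one on each meridian. After a homotopy, it coincides near $L$ with the angular coordinate of a suitable framing. We multiply it by a smooth positive function on $\R^3\setminus L$ which equals $\varrho$ near $L$.

The function $\varrho^2$ is smooth near $L$. On $L$, it vanishes with its gradient, and its Hessian is twice the projection onto the normal plane. So $\cH(\varrho^2)=-\Delta_y(\varrho^2)\le-2$ on $L$. Let
\[
\psi=\psi_0-\vartheta_0\,\varrho^2\,\frac{\cH\psi_0}{\cH(\varrho^2)},
\]
where $\vartheta_0$ is a cut-off function, equal to $1$ near $L$ and supported in a thin tube around $L$. If the tube is thin enough, then
\begin{equation}\label{psi}
\psi=0,\quad D\psi=D\psi_0,\quad\cH\psi=0\quad\mbox{on}\ L,\qquad|\psi|\ge c\varrho\quad\mbox{near}\ \Sigma .
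\end{equation}

\textbf{Step~3.} Let $\vartheta_\ep$ be a cut-off function, equal to $1$ in $T_{4\ep}$ and supported in $T_{5\ep}$, with $|\nabla\vartheta_\ep|\le C/\ep$. Here and below, $\nabla$ is the gradient in $(y,t)$. Put $\phi_\ep=\vartheta_\ep\cH\psi$. By \eqref{psi}, $|\phi_\ep|\le C\ep$ and $|\nabla\phi_\ep|\le C$. Since $\Gamma$ is locally integrable and the measure of $T_{5\ep}$ tends to zero, we have
\[
\Gamma*\phi_\ep=o(\ep),\qquad\nabla(\Gamma*\phi_\ep)=\Gamma*\nabla\phi_\ep=o(1),
\]
uniformly on bounded sets as $\ep\to0$.

The smooth function $\psi_\ep=\psi-\Gamma*\phi_\ep$ satisfies $\cH\psi_\ep=0$ in $T_{4\ep}$. By \eqref{hull} and Lemma~\ref{l4}, there is $w\in\cV$ with $|w-\psi_\ep|\le\ep^4$ in $K_\ep$. The interior estimates for the heat equation give $|\nabla(w-\psi_\ep)|\le C\ep^2$ in $T_{\ep/2}$. Thus
\begin{equation}\label{close}
|w-\psi|=o(\ep)\ \ \mbox{in}\ K_\ep,\qquad|\nabla(w-\psi)|=o(1)\ \ \mbox{in}\ T_{\ep/2}.
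\end{equation}

By \eqref{psi} and \eqref{close}, for small $\ep$ the function $w$ has no zero in $K_\ep\setminus T_{\ep/4}$. Consider a disc of radius $\ep/2$ normal to $L$. On this disc, the differential of $w$ differs by $o(1)$ from a constant linear map with uniformly bounded inverse, and $w=o(\ep)$ at the center. So $w$ has exactly one zero in the disc. This zero is non-degenerate and depends smoothly on the center. Fixing a small $\ep$, we conclude that $\{w=0\}\cap K_\ep$ is a normal graph $L'$ over $L$, along which $Dw$ has rank two. There is a diffeomorphism $\Phi$, isotopic to the identity and supported in $T_{\ep/2}$, with $\Phi(L)=L'$.

\textbf{Step~4.} It remains to find $B$. The zero set of $w\circ\Phi$ in $K_\ep$ is $L$, and $K_\ep$ is a neighborhood of $L$. Therefore
\[
\mathcal N=L\cup\{(y,t)\in\Pi:\ w(\Phi(y,t))\ne0\}
\]
is an open set containing $\Sigma$. Choose a closed solid ellipsoid $\mathcal E\subset\mathcal N$ which contains the disc $D$ in its interior. Take $\vartheta\in C_c^\infty(\mathcal N)$ equal to $1$ on $\Sigma$, and let $\Theta_s$ be the flow of the vector field $-\vartheta y_2\partial_{y_2}$. It preserves $\mathcal N$, and
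\[
\Theta_s(y_1,y_2,t)=(y_1,e^{-s}y_2,t)\qquad\mbox{for}\ (y,t)\in\Sigma,\ s\ge0 .
\]
So for large $s$, $\Theta_s(L)$ lies in the interior of $\mathcal E$. Then $\Theta_{-s}(\mathcal E)$ is contained in $\mathcal N$ and contains $L$ in its interior. The set $B=\Phi(\Theta_{-s}(\mathcal E))$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Take $w$ and $B$ from Proposition~\ref{p3}, and let $L'=\{w=0\}\cap B$. Let $u_n$ be the solutions given by Theorem~\ref{th1}, and put
\[
A_n(y,t)=(\lambda_ny_1,\ b_n+\lambda_ny_2,\ 2\lambda_n^2t),\qquad v_n=c_ne^{2\lambda_n^2t}\,u_n\circ A_n .
\]
Then $v_n\to w$ in $C^1$ near $B$. Fix a thin tube around $L'$ in the interior of $B$. For large $n$, the function $v_n$ has no zero in the rest of $B$, and it has exactly one zero, which is non-degenerate, in each normal disc of the tube. So $\{v_n=0\}\cap B$ is a normal graph over $L'$, and $Dv_n$ has rank two along it.

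The factor $c_ne^{2\lambda_n^2t}$ is positive, and $A_n$ is an affine map which preserves the orientation. Hence, for all large $n$, the solution $u_n$ and the set $A_n(B)$ have the properties stated in the theorem.
\end{proof}

\appendix

\section{Estimates for the Green's function}

\begin{lemma}\label{lA1}
Let $\ep>0$, and let $h$ be continuous with $|h(x)|\le e^{-(1+\ep)|x|}$. Then
\[
|G*h|+|\nabla(G*h)|\le C_\ep e^{-|x|}.
\]
If in addition $h$ is radial, then for $|x|\ge1$,
\[
(G*h)(x)=c(h)\,g(|x|)+O\bigl(e^{-(1+\ep)|x|}\bigr),\qquad c(h)=\frac1{4\pi}\int_{\R^3}h(x)e^{x_1}\,dx,
\]
and the gradient of the remainder satisfies the same bound.
\end{lemma}

\begin{proof}
By the triangle inequality, the left hand side of the first estimate is at most
\[
Ce^{-|x|}\int_{\R^3}\Bigl(\frac1{|x-x'|}+\frac1{|x-x'|^2}\Bigr)e^{-\ep|x'|}\,dx'\le C_\ep e^{-|x|}.
\]
If $h$ is radial and $r=|x|$, then
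\[
(G*h)(x)=\frac{e^{-r}}r\int_0^rs\sinh s\;h(s)\,ds+\frac{\sinh r}r\int_r^\infty se^{-s}h(s)\,ds .
\]
When we differentiate in $r$, the two terms coming from the limits of integration cancel. Since $c(h)=\int_0^\infty s\sinh s\;h(s)\,ds$, the second statement follows.
\end{proof}

\begin{lemma}\label{lA2}
There is $A>0$, such that for $|x|\ge1$,
\[
Q(x)=A\,g(|x|)+O\bigl(e^{-(1+\frac\nu2)|x|}\bigr),\qquad(f(Q)*Q)(x)=4\pi A^2g(|x|)+O\bigl(e^{-(1+\frac\nu2)|x|}\bigr),
\]
and the gradients of the remainders satisfy the same bound. In particular, $Q\le Ce^{-|x|}$ and $|\nabla Q|\le CQ$.
\end{lemma}

\begin{proof}
We have $f(Q)/Q\to0$ at infinity. By comparison, for any $\ep\in(0,1)$,
\[
c_\ep e^{-(1+\ep)|x|}\le Q(x)\le C_\ep e^{-(1-\ep)|x|}.
\]
So $|f(Q)|\le Ce^{-(1+3\nu/4)|x|}$. Applying Lemma~\ref{lA1} to $Q=G*f(Q)$, we obtain the first expansion with $A=c(f(Q))$. The lower bound for $Q$ shows that $A>0$.

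Next, $f(Q)*Q=G*h$, where $h=f(Q)*f(Q)$ is radial and $|h|\le Ce^{-(1+\nu/2)|x|}$. By Fubini's theorem, $4\pi c(h)=(4\pi A)^2$. This gives the second expansion.
\end{proof}

\end{document}
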